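\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\P}{{\mathbb P}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbf C}}
\newcommand{\R}{{\mathbf R}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}

\begin{document}
\title{Canonical forms for linear systems of hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

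\begin{abstract}
A linear system of forms of degree $d$ has a canonical form if there is
exactly one shortest list of $d$-th powers of linear forms whose span contains
it. We prove that a general system of any dimension, in three or more variables
and of degree at least four, has a canonical form only when it consists of a
single ternary quintic. For one form this is due to Galuppi and Mella. The proof
for several forms uses a degeneration to scrolls over elliptic curves, and a
topological argument based on real hypersurfaces with many solitary points.
\end{abstract}
\maketitle

\section{Introduction}
A general ternary quintic is a sum of seven fifth powers of linear forms, and
Hilbert discovered that the quintic determines the seven summands. In the same
way a general quaternary cubic determines the five cubes of Sylvester's
pentahedron, and a general pencil of quadrics determines the squares which
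diagonalize it. Such an expression is a \emph{canonical form}. By contrast,
a general net of plane cubics lies in the span of six cubes in two different
ways, as London showed.

Let $\Lambda$ be a general $r$-dimensional space of complex forms of degree $d$
in $n+1$ variables. A set of $s$ linear forms $L_1,\dots,L_s$, each taken up to
a scalar, is a \emph{polar $s$-hedron} of $\Lambda$ if $\Lambda$ lies in the
span of $L_1^d,\dots,L_s^d$. Their number can be finite and positive only if
\begin{equation}\label{perfect}
 r\le s \quad\text{and}\quad s\,(n+r)=r\binom{n+d}{d},
\end{equation}
and we then call $(n,d,r,s)$ \emph{perfect}. Chipalkatti \cite{Ch} counted the
polar polyhedra for several perfect quadruples, and posed the problem for the
others. The first question about this number is when it equals one. For
$n=1$ it always does \cite{CR}. For $n\ge2$ and $d\ge 2$ the known instances are
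\begin{equation}\label{list}
 (n,2,2,n+1),\quad (2,2,4,4),\quad (3,3,1,5),\quad (2,5,1,7).
\end{equation}
Whether there are more is the equal-degree case of \cite[Question 1]{AGMO}.

\subsection{A Summary of Results}
We answer this question in all degrees from four onwards, for any number of
forms and any number of variables.

\begin{Theorem}\label{main}
Let $n\ge2$, $d\ge4$ and $1\le r\le\binom{n+d}{d}$. A general $r$-dimensional
space of forms of degree $d$ in $n+1$ variables has a unique polar polyhedron
with the least possible number of sides if and only if $(n,d,r)=(2,5,1)$.
\end{Theorem}

Equivalently, in this range the Segre--Veronese variety $\P^{r-1}\times\P^n$
of bidegree $(1,d)$ is generically identifiable only in Hilbert's case. The
theorem does not say that a perfect quadruple admits polar $s$-hedra, and we do
not need to know this. Degrees two and three are not settled here, although
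Proposition \ref{elliptic} covers cubics with $n\ge 3$ and $s\le3r$.

There are two methods, and the ratio $s/r$ decides between them. When it is
small, we pass to a subproblem and degenerate $\P^n$ to a scroll over an
elliptic curve. Semistable bundles show that the limit problem has solutions.
It has at least two, because the scroll is irrational.

When $s/r$ is large we work over the reals. The idea is visible for one form of
even degree. Sums of real $d$-th powers lie in a convex cone which contains no
line, so the map which adds $s$ of them has to fold somewhere, and near a fold
it is not injective. There is no such cone for odd degree or for several
forms. A real hypersurface with many isolated real points provides a local
substitute. Neither method uses a computer.

The case $r=1$ was settled by Galuppi and Mella \cite{GM}, following Mella
\cite{Me}, and we quote it. Pairs of ternary forms, also of different degrees,
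are treated in \cite{AGMO,BG}, and the case $r=s$ in \cite{AGMO}. Casarotti and
Mella \cite{CM} prove non-identifiability for Segre--Veronese varieties of
large degrees by the Noether--Fano inequality. For numerical experiments see
\cite{AGMO,HOOS}. We know of no earlier general result for $n\ge3$ and
$2\le r<s$.

Several ingredients are borrowed. Distributing points among blocks of forms is
familiar from the study of secant defects \cite{AOP,BCC}, and bounding a degree
by specialization goes back to \cite{Me,AGMO}. Elliptic curves enter this
problem in \cite{Ch}, in a different way. Finite zero sets of sums of squares
are used for moment problems in \cite{DK}, and our positivity argument resembles
prestress stability in the theory of frameworks \cite{CW}.

\section{Preliminaries}
Assume $n\ge2$. Let $P_j$ be the space of complex polynomials of degree at most
$j$ on $\A^n$, and put $N_j=\dim P_j=\binom{n+j}{n}$ and $N=N_d$. For
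$Z\subseteq\A^n$, let $I_Z\subseteq P_d$ be the subspace vanishing on $Z$.
A double point imposes the vanishing of a polynomial and of its differential.

Apolarity identifies the forms of degree $d$ with $P_d^*$, so that
$(x_0+a_1x_1+\dots+a_nx_n)^d$ becomes the evaluation $\ev_y$ at
$y=(a_1,\dots,a_n)$. Polar $s$-hedra are therefore described by the fibres of
\[
 \pi:(\A^n\times\C^r)^s\lra\Hom(P_d,\C^r),\qquad
 (y_i,w_i)_i\longmapsto\sum_i\ev_{y_i}\otimes\, w_i .
\]
The least $s$ for which $\pi$ is dominant satisfies $r\le s\le N$. If the
source then has larger dimension than the target, a general $\Lambda$ has
infinitely many polar $s$-hedra. So \emph{from now on $(n,d,r,s)$ is perfect}.
Put
\[
 q=N-s,\qquad \theta=\frac sr=\frac qn=\frac N{n+r}.
\]
Let $D\ge0$ be the number of polar $s$-hedra of a general $\Lambda$, so that
$\deg\pi=s!\,D$. We have to prove that $D\ne1$.

Call a point of the source \emph{regular} if $d\pi$ is invertible there. Dually,
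this says that no nonzero $\xi\in P_d\otimes(\C^r)^*$ satisfies
\[
 \xi(y_i)=0,\qquad d\langle\xi,w_i\rangle(y_i)=0\qquad(1\le i\le s).
\]
If some fibre has two regular points which do not differ by a permutation,
then $D\ge2$ by the inverse function theorem.

We use two published theorems.

\begin{Theorem}[Alexander--Hirschowitz \cite{AH}]\label{AH}
For $j\ge3$, a set of $t$ general double points imposes
$\min\{t(n+1),N_j\}$ conditions on $P_j$, unless $(n,j,t)$ is $(2,4,5)$,
$(3,4,9)$, $(4,4,14)$ or $(4,3,7)$.
\end{Theorem}
In each exception $t(n+1)$ equals $N_j$ or $N_j+1$.

\begin{Theorem}[Galuppi--Mella \cite{GM}]\label{GM}
For $r=1$, $n\ge2$ and $d\ge3$, one has $D=1$ exactly when $(n,d)=(3,3)$ or
$(2,5)$.
\end{Theorem}

\subsection{The partial problem}
Write $\theta=s'/r'$ in lowest terms. Then $r'$ divides both $n$ and $r$.
Consider $r'$ forms and $s$ points, of which only the first $s'$ may move:
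\begin{gather*}
 \psi:(\A^n\times\C^{r'})^s\lra(\A^n)^{s-s'}\times\Hom(P_d,\C^{r'}),\\
 (y_i,w_i)_i\longmapsto\Big((y_i)_{i>s'},\ \sum_i\ev_{y_i}\otimes\, w_i\Big).
\end{gather*}
Source and target have the same dimension, because $ns'=qr'$. Write
$\deg\psi=s'!\,D'$. A point is regular for $\psi$ when no nonzero
$\xi\in P_d\otimes(\C^{r'})^*$ vanishes at all the $y_i$ and has
$d\langle\xi,w_i\rangle(y_i)=0$ for $i\le s'$.

\begin{Proposition}\label{partial}
If $D'\ge2$, then $D\ge2$.
\end{Proposition}
\begin{proof}
Put $\nu=r/r'$ and $\C^r=(\C^{r'})^\nu$. Split $\{1,\dots,s\}$ into blocks
$J_1=\{1,\dots,s'\},J_2,\dots,J_\nu$ of size $s'$. Take points $(y_i,w_i)$ and
$(\tilde y_i,\tilde w_i)$ of a general fibre of $\psi$ which do not differ by a
permutation. Both are regular, each of $(y_i)$, $(\tilde y_i)$ is a general
$s$-tuple, and $\tilde y_i=y_i$ for $i>s'$.

Place the $w_i$ and $\tilde w_i$ in the first summand of $\C^r$. Let $u_i=0$ for
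$i\in J_1$, and let $u_i$ be a general vector of the $j$-th summand for
$i\in J_j$, $j\ge2$. Then $(y_i,w_i+u_i)$ and $(\tilde y_i,\tilde w_i+u_i)$ lie
in one fibre of $\pi$. To see that they are regular, write
$\xi=(\xi_1,\dots,\xi_\nu)$. The conditions on differentials indexed by $J_1$
involve only $\xi_1$, and force $\xi_1=0$. Those indexed by $J_j$ then involve
only $\xi_j$. They force $\xi_j=0$, since a general point is regular for $\psi$.
\end{proof}

\section{Scrolls over elliptic curves}
We need a standard fact about bundles in genus one; compare \cite{At}. A
\emph{modification} of a vector bundle $\GG$ at distinct points $c_i$ is the
subsheaf of sections killed by chosen nonzero functionals on the fibres
$\GG_{c_i}$.

\begin{Lemma}\label{semistable}
On an elliptic curve, let $\GG'$ be a general modification of $\GG$ at a given
number of general points. If $\Hom(\GG,\GG')=0$, then $\GG'$ is semistable.
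\end{Lemma}
\begin{proof}
The modifications form an open subset of a Quot scheme. Its Kodaira--Spencer
map $\Hom(\GG',\GG/\GG')\ra\Ext^1(\GG',\GG')$ is onto, because
$\Ext^1(\GG',\GG)$ is dual to $\Hom(\GG,\GG')$. If the general $\GG'$ were
unstable, its maximal destabilizing subbundle $\GG_1$ would deform with it in
every direction. The surjection $\Ext^1(\GG',\GG')\ra\Ext^1(\GG_1,\GG'/\GG_1)$
would then be zero. But its target is nonzero by Riemann--Roch.
\end{proof}

\begin{Proposition}\label{elliptic}
One has $D\ge2$ in each of the following cases:
\begin{enumerate}
\item[(a)] $n=2$, $d\ge4$, $\lceil\theta\rceil\le3d-9$ and $q+s'<6d-9$;
\item[(b)] $n\ge3$, $d\ge3$ and $\theta\le2d-3$.
\end{enumerate}
\end{Proposition}
\begin{proof}
Let $C\subseteq\P^n$ be a smooth complete intersection of degrees
$(\delta_1,\dots,\delta_{n-1})=(3)$ in case (a), and $(2,2,1,\dots,1)$ in case
(b), not contained in the hyperplane at infinity. It is an elliptic curve. Put
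\[
 \LL_0=\O_C(d),\qquad \LL_a=\O_C(d-\delta_a),\qquad
 \EE=\LL_0\oplus\dots\oplus\LL_{n-1}.
\]
Then $\ell=\deg\EE=h^0(\EE)$ equals $6d-9$, respectively $4(nd-n-1)$. Put
$\mu=\lceil\theta\rceil$ and $k=\ell-q=\sum_a(\deg\LL_a-\theta)$. The hypotheses
give $\deg\LL_a\ge\mu$, with equality for at most one $a$, and hence $k>n$.
They also give $k>s'$; in case (b) this is because $q+s'\le2n\theta<\ell$.

Let $Y_0=(C\cap\A^n)\times\A^{n-1}$, an affine chart of the scroll $\P(\EE)$. A
section $\sigma$ of $\EE$ gives the function
$\sigma_0(c)+\sum_{a\ge1}u_a\sigma_a(c)$ on $Y_0$. Consider the analogue of
$\psi$ with $k$ points, of which $s'$ move:
\[
 \psi_0:(Y_0\times\C^{r'})^k\lra Y_0^{\,k-s'}\times\Hom(H^0(\EE),\C^{r'}).
\]
Again the two sides have the same dimension.

\smallskip
\noindent\emph{Step 1: $\psi_0$ is dominant.}
Take $k$ points of $\P(\EE)$ over distinct points $c_i\in C$. They define a
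modification $\KK\subseteq\EE$ of degree $q$, whose sections are the functions
vanishing at all $k$ points. Such a function is singular at the $i$-th point
exactly when the section vanishes in the fibre $\KK_{c_i}$. (For a point with
$u=0$, both conditions say that $\sigma_0$ vanishes twice at $c_i$ and the other
$\sigma_a$ vanish once.) Let $\FF$ be the modification of $\O_C^{\,r'}$ given by
the $w_i$ at the $s'$ moving points. Regularity then means that
\[
 H^0(\KK\otimes\FF)=\Hom(\FF^*,\KK)=0 .
\]
This is an open condition on $(\P(\EE)\times\C^{r'})^k$, so one example
suffices. Both $\KK$ and $\FF^*$ have slope $\theta$.

Choose the $c_i$ general. Use $\deg\LL_a-\mu$ of them to modify the summand
$\LL_a$. This gives a sum $\EE'$ of pairwise non-isomorphic line bundles of
degree $\mu$. If $\theta=\mu$, then $\KK=\EE'$ is semistable. Otherwise make
general modifications at the remaining $n\mu-q$ points. Endomorphisms of $\EE'$
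are diagonal, so $\Hom(\EE',\KK)=0$, and $\KK$ is semistable by Lemma
\ref{semistable}.

Now let any $s'$ of the points be the moving ones, with general $w_i$. As
$s'\ge r'$, we have $H^0(\FF)=0$, so $\FF$ is semistable by the same lemma. It
is stable, since $r'$ and $s'$ are coprime. Thus $\Hom(\FF^*,\KK)=0$ unless
$\FF^*$ is one of the at most $n$ Jordan--H\"older factors of $\KK$. But
$\det\FF^*$ is the class of the sum of the moving $c_i$, and this takes
$\binom{k}{s'}\ge k>n$ values as the subset varies. Some subset therefore gives
a regular point.

\smallskip
\noindent\emph{Step 2: there are two solutions.}
Fix $k-s'$ general points. If the general fibre of $\psi_0$ were a single orbit
of the symmetric group, the product of $\Sym^{s'}(Y_0\times\C^{r'})$ with an
affine space would be rational. This is impossible, since it dominates $C$ by
adding the $c_i$. So some fibre contains two regular points which do not differ
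by a permutation.

\smallskip
\noindent\emph{Step 3: the solutions deform.}
Let $g_1,\dots,g_{n-1}$ be the affine equations of $C$. Since $C$ is a complete
intersection, $P_d$ maps onto $H^0(\LL_0)$, and the kernel consists of the sums
$\sum h_ag_a$ with $h_a\in P_{d-\delta_a}$. This kernel maps onto
$\bigoplus_{a\ge1}H^0(\LL_a)$ by restricting the $h_a$, with a kernel $Q$ of
dimension $N-\ell$. Choose $N-\ell$ points imposing independent conditions on
$Q$, and let $W\subseteq P_d$ be the space vanishing at them. Then
$P_d=W\oplus Q$. So $W=W_0\oplus W_1$, where $W_0\simeq H^0(\LL_0)$ and
$W_1\simeq\bigoplus_{a\ge1}H^0(\LL_a)$ under the maps above.

Consider the smooth family
\[
 Y_\epsilon=\{(y,u)\in\A^n\times\A^{n-1}: g_a(y)=\epsilon u_a\text{ for all }a\}.
\]
It is $\A^n$ for $\epsilon\ne0$, and $Y_0$ for $\epsilon=0$. Take the functions
$F(y)$ for $F\in W_0$, and $\sum h_a(y)u_a$ for $F=\sum h_ag_a$ in a basis of
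$W_1$. They span $H^0(\EE)$ on $Y_0$, and $W$ on $Y_\epsilon$. Carry the $k-s'$
fixed points along local sections. By the implicit function theorem, the two
regular solutions persist for small $\epsilon\neq0$.

Finally, add the $N-\ell$ chosen points to the fixed ones, which makes $s-s'$ in
all. Their evaluations are a basis of the annihilator of $W$. With suitable
coefficients at these points, the two solutions become regular points of one
fibre of $\psi$. Hence $D'\ge2$, and Proposition \ref{partial} applies.
\end{proof}

\section{Solitary points}
The following lemma requires no knowledge of the complex fibre.

\begin{Lemma}\label{fold}
Let $\Phi:\R^M\ra\R^M$ be a polynomial map whose Jacobian determinant is not
identically zero. Let $\Omega$ be a closed ball centred at $x_0$, and put
$v_0=\Phi(x_0)$. Assume that $\Phi^{-1}(v_0)\cap\Omega=\{x_0\}$, and that $v_0$ is
not an interior point of $\Phi(\Omega)$. Then some fibre of $\Phi$ has two
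regular points in $\Omega$.
\end{Lemma}
\begin{proof}
Take an open ball $U$ about $v_0$ which misses $\Phi(\partial\Omega)$. The parity
of the number of preimages in $\Omega$ is the same for all regular values in
$U$. It is even, since $U\not\subseteq\Phi(\Omega)$. There are regular points
arbitrarily near $x_0$, so $U\cap\Phi(\Omega)$ contains an open set. A regular
value in this set has at least two preimages.
\end{proof}

\begin{Definition}
A \emph{solitary system} consists of a real polynomial $f$ of degree $d$,
irreducible over $\C$, and a finite set $G\subseteq\R^n$ of at least two points,
at each of which $f$ and $df$ vanish and the Hessian $d^2f$ is definite.

Let $B\subseteq\A^n$ be the hypersurface $f=0$, and let $\eta=N-\dim I_G$. Put
$\varepsilon=0$ if the real points of $B$ are Zariski dense, and $\varepsilon=1$
otherwise. An integer $t\ge1$ is \emph{admissible} if double points at $t$
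general points of $B$ impose $t(n+1)$ conditions on $I_G$.
\end{Definition}

Note that $\varepsilon=0$ when $d$ is odd, and that positive integers below an
admissible one are admissible. Since $B$ is irreducible, the pairs $(y,\bar y)$
are Zariski dense in $B\times B$.

\begin{Proposition}\label{real}
Let $r\ge2$ and $d\ge3$. Suppose there is a solitary system for which one of the
following holds:
\begin{enumerate}
\item[(i)] $s\le\eta$;
\item[(ii)] $\theta$ is an integer and $\theta+\varepsilon\le\eta$;
\item[(iii)] $s-\eta+\varepsilon\le(r-1)t$ for some admissible $t\le\theta$.
\end{enumerate}
Then $D\ne1$.
\end{Proposition}
\begin{proof}
We begin with (i) and (iii), and may assume that $\pi$ is dominant. If
$s\le\eta$, put $s_2=0$. Otherwise choose $s_2$ with
$s-\eta\le s_2\le s-\eta+\varepsilon$, taking it even if $\varepsilon=1$. Put
$s_1=s-s_2$. Then $1\le s_1\le\eta$, and we choose $y_1,\dots,y_{s_1}\in G$
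imposing independent conditions on $P_d$. Put $u_i=0\in\C^{r-1}$ for $i\le s_1$.

We claim that for general $(y_i,u_i)\in B\times\C^{r-1}$, $i>s_1$, the map
\[
 \alpha:\big((y_i)_{i>s_1},(u_i)_{1\le i\le s}\big)\longmapsto
 \sum_i\ev_{y_i}\otimes\, u_i
\]
has injective differential. Here the $y_i$ are varied in $\A^n$, not only in
$B$. The claim is clear if $s_2=0$. Otherwise specialize the $u_i$, $i>s_1$, to
coordinate vectors, using each at most $t$ times. The differential splits
according to the $r-1$ coordinates. It is then enough to show that the $s$ points
still impose independent conditions when any $t_1$ of the last $s_2$ are doubled,
for $1\le t_1\le t$.

The double points together with $y_1,\dots,y_{s_1}$ are independent, by
admissibility. The space of polynomials which they define does not contain $f$,
as $f$ is smooth at a general point of $B$. So none of its nonzero members
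vanishes on $B$. Further general points of $B$ therefore impose new conditions
until nothing is left. The number of conditions required is
$s+nt_1\le s+q=N$, and the claim follows. In particular $y_1,\dots,y_s$ impose
independent conditions.

By density we may take the $(y_i,u_i)$, $i>s_1$, to be real if $\varepsilon=0$,
and in conjugate pairs if $\varepsilon=1$. Give the source of $\pi$ the
corresponding real structure, namely conjugation followed by the exchange of
paired indices. Then $\pi$ maps real points to real points. For $i\le s_1$ let
$\lambda_i=\pm1$ be the sign of the Hessian of $f$ at $y_i$, and for $i>s_1$ let
$\lambda_i=0$. Put $w_i=(u_i,\lambda_i)$ and $x_0=(y_i,w_i)_i$. Write
$\pi(x_0)=(v_0',v_0'')$, where $v_0''$ is the last form, so that $v_0''(f)=0$.

Let $x=(\tilde y_i,\tilde u_i,\tilde\lambda_i)_i$ be a real point near $x_0$ with
$\pi(x)=(v_0',v'')$. The map $\alpha$ is injective on a neighbourhood of the base
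point, uniformly in the parameters $\tilde y_1,\dots,\tilde y_{s_1}$. Its value at
the base point is $v_0'$ whatever these parameters are, since $u_i=0$ for
$i\le s_1$. Hence $\tilde u_i=u_i$ for all $i$, and $\tilde y_i=y_i\in B$ for
$i>s_1$. It follows that
\begin{equation}\label{positive}
 v''(f)=\sum_{i\le s_1}\tilde\lambda_i\, f(\tilde y_i)\ \ge\ 0,
\end{equation}
with equality only if $\tilde y_i=y_i$ for all $i$. If $v''=v_0''$, independence of
the points now gives $x=x_0$. Moreover, no $(v_0',v'')$ with $v''(f)<0$ comes from
a real point near $x_0$. Lemma \ref{fold} applies to a small ball, and gives two
regular points in one fibre. They are too close to $x_0$ to differ by a
permutation. So $D\ge2$.

In case (ii) we have $r'=1$ and $s'=\theta$. Since $r\ge2$, we have
$\theta(n+1)<N$, so $\theta$ general double points are independent by Theorem
\ref{AH}. Another $s-\theta=N-\theta(n+1)$ general simple points kill the
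remaining polynomials. Hence $\psi$ is dominant.

Choose $y_1,\dots,y_\theta\in G$ imposing independent conditions. If
$\varepsilon=1$ and $s-\theta$ is odd, choose $y_{\theta+1}\in G$ independent of
them as well. Take the other points general on $B$, real or in conjugate pairs.
All $s$ points are independent, because $s\le N-1$ and $I_B$ is spanned by $f$.
Give $y_1,\dots,y_\theta$ the coefficients $\pm1$ as before, and the others the
coefficient $0$. The points $y_i$ with $i>\theta$ are part of the value of
$\psi$, so they are fixed along its fibres, and (\ref{positive}) holds with
$s_1=\theta$. Lemma \ref{fold} gives $D'\ge2$, and Proposition \ref{partial}
gives $D\ge2$.
\end{proof}

Admissibility can be tested at the solitary points themselves. Call a tensor
$\tau\in\Sym^2T_\gamma\A^n$ \emph{traceless} if $d^2f_\gamma(\tau)=0$.

\begin{Lemma}\label{jets}
Let $S\subseteq G$ have $t$ elements. Assume that
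\begin{enumerate}
\item[(a)] the map $I_G\ra\bigoplus_{\gamma\in S}T_\gamma^*\A^n$ which takes
differentials is onto, with kernel $K$;
\item[(b)] there are traceless tensors $\tau_\gamma$, $\gamma\in S$, such that the
$t$ functionals $F\mapsto d^2F_\gamma(\tau_\gamma)$ are independent on $K$.
\end{enumerate}
Then $t$ is admissible.
\end{Lemma}
\begin{proof}
The traceless tensors are spanned by the squares of the isotropic vectors of
$d^2f_\gamma$. By multilinearity of a nonzero minor, we may assume that
$\tau_\gamma=\zeta_\gamma^2$ with $\zeta_\gamma$ isotropic. By the Morse lemma there
is an arc $y=\gamma+z\zeta_\gamma+O(z^2)$ in $B$. For $F\in I_G$, as $z\ra0$,
\[
 dF_y\lra dF_\gamma,\qquad
 2z^{-2}\big(dF_y(y-\gamma)-F(y)\big)\lra d^2F_\gamma(\zeta_\gamma^2).
\]
The $t(n+1)$ limit functionals are independent on $I_G$. So are the conditions
imposed by the $t$ double points for small $z\ne0$.
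\end{proof}

\section{Three solitary systems}
\subsection{Plane curves}\label{plane}
Let $n=2$, $d\ge4$, and let $B$ be the image of the line $u+v+1=0$ under
$(u,v)\mapsto(u^d,v^d)$. This curve is well known; see \cite{Mi,Oka}. Two
points of the line with the same image have the same $|u|$ and $|v|$, so they are
equal or conjugate. Thus $B$ is a real rational curve of degree $d$.

Its double points come from the triangles with sides $u,v,1$ whose angles are
multiples of $\pi/d$, and there are $\binom{d-1}2$ of these. At each one the two
branches are conjugate. They are transversal, because $v/u$ is not real. So the
Hessian is definite there. The nodes of an irreducible plane curve of degree $d$
impose independent conditions on $P_d$. We obtain a solitary system with
\[
 \eta=\tbinom{d-1}{2}=N-3d,\qquad\varepsilon=0 .
\]

\subsection{Complete intersections}\label{ci}
Assume that $n\ge3$ and $d\ge4$, or that $n=2$ and $d\ge7$ is odd. Put
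\[
 e=\lfloor d/2\rfloor,\qquad m=d-e .
\]
Let $g_1,\dots,g_n\in P_e$ be general real polynomials close to
$\prod_{j=1}^e(x_a-j)$, $1\le a\le n$. They meet transversally in a set $G$ of
$e^n$ real points. Take
\[
 f=p_1g_1^2+\dots+p_ng_n^2,
\]
where the $p_a\in P_{d-2e}$ are general among real polynomials positive on $G$.
By Bertini's theorem $f$ is irreducible, so $(f,G)$ is a solitary system. Let $h$
be the Hilbert function of $G$. The Koszul complex gives
\begin{equation}\label{koszul}
 \eta=h(d)=N-nN_m+\tbinom n2N_{d-2e},\qquad h(m)=N_m-nN_{m-e}.
\end{equation}
As the $g_a$ vary, the monodromy on $G$ is the full symmetric group
\cite[Ch.~III, \S1]{ACGH}. In particular any $t\le h(j)$ points of $G$ impose
independent conditions on $P_j$. Moreover, any $t\le h(e)=N_e-n$ points of $G$ form
a general $t$-tuple in $\A^n$. Indeed, the choices of $g_1,\dots,g_n$ through $t$
independent points form a vector bundle over an open subset of $(\A^n)^t$.

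\begin{Lemma}\label{tstar}
The following integer is admissible:
\[
 t^*=\begin{cases}
 \binom{n+1}2-1&\text{if }d=4,\\
 h(3)=(n+1)(n^2-n+6)/6&\text{if }d=5,\\
 \lfloor N_m/2\rfloor&\text{if }d\ge6.
 \end{cases}
\]
\end{Lemma}
\begin{proof}
We apply Lemma \ref{jets} to any $t^*$ points $S\subseteq G$. By (\ref{koszul}) we
have $t^*\le h(m)$; for $d\ge6$ this follows from $2n\le N_3$ and
$2n(n+1)\le N_4$. The polynomial $\sum h_ag_a$, with $h_a\in P_m$, has
differential $\sum h_a(\gamma)\,dg_a$ at $\gamma$. This proves (a). For (b) we use
the $g_a$ as local coordinates, in which the Hessian of $f$ is diagonal.

If $d=4$, the Hessian is the same at all points. Let the $\tau_\gamma$ run through
a basis of the traceless tensors. The functionals are independent on the
products $g_ag_b$.

If $d=5$, then $t^*\le\binom n2(n+1)$. Split $S$ into at most $\binom n2$ sets of
at most $n+1$ points, labelled by distinct pairs $a<b$. Each set is affinely
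independent. On the set labelled $(a,b)$ use the tensor $\partial_a\partial_b$. The
functionals are independent on $\sum_{a<b}g_ag_bP_1$.

Let $d\ge6$, and let $J\subseteq P_m$ be the space vanishing on $S$. Then
$\dim J=N_m-t^*\ge t^*$ and $g_1J\subseteq K$. The set $S$ contains
$t_1=\min\{t^*,N_e-n\}$ general points, and $(n+1)t_1\ge N_m+2$. If $t_1=t^*$, this
holds because $N_m\ge7$. Otherwise it follows from
$(n+1)N_e-N_{e+1}=neN_e/(e+1)$ and $e\ge3$. By Theorem \ref{AH}, no nonzero member
of $J$ is singular along $S$. So the images of the tangent spaces $T_\gamma\A^n$,
$\gamma\in S$, span $J^*$.

The dimension of the span of $j$ of these images depends only on $j$, by
monodromy. It is a concave function of $j$, by submodularity. Hence it is at least
$j\dim J/t^*\ge j$. By Rado's theorem on independent transversals \cite{Ra}, there
are vectors $\zeta_\gamma$ for which the functionals
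$F\mapsto dF_\gamma(\zeta_\gamma)$ are independent on $J$. For $F\in J$ we have
$d^2(g_1F)_\gamma=2\,dg_1\,dF_\gamma$. Contraction with $dg_1$ maps the traceless
tensors onto $T_\gamma\A^n$, since a definite form is not divisible by $dg_1$. So
these functionals are of the kind required in (b).
\end{proof}

\subsection{Pentagons}\label{pentagon}
A few quintic cases need a larger set $G$. Let $d=5$ and $3\le n\le6$. On the real
plane, with $z=x_1+ix_2$, the polynomial
\[
 \varphi=\operatorname{Re}(z^5)+2|z|^4-\tfrac32|z|^2+\tfrac12
\]
is singular with positive definite Hessian at the five points $z^5=-1$, where it
vanishes. Write $\A^n$ as a product of $\lfloor n/2\rfloor$ planes and, if $n$ is
odd, a line. Let $f$ be the sum of a copy of $\varphi$ for each plane and of
$(x^2-1)^2(x+2)$ for the line. Its leading form defines a smooth hypersurface in
$\P^{n-1}$, so $f$ is irreducible. Let $G$ be the product of the pentagons and, if
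$n$ is odd, of $\{\pm1\}$.

Label the vertices of a pentagon $1,\dots,5$, with weights $0,1,1,2,2$. Label the
two points of the line $1,2$, with weights $0,1$. For each label there is a
polynomial, of degree equal to its weight, which vanishes at the earlier points
but not at this one. Products of these polynomials form a triangular system on
$G$. So the points of total weight at most $5$ are independent on $P_5$, and
\begin{equation}\label{pent-eta}
 \eta\ge10,\ 25,\ 50,\ 117\qquad\text{for }n=3,\ 4,\ 5,\ 6 .
\end{equation}

\begin{Lemma}\label{pent-t}
The integers $9,13,19$ are admissible for $n=3,4,6$ respectively.
\end{Lemma}
\begin{proof}
For $n=3$, let $S$ be $G$ without the point $(5,2)$. For $n=4$, take the $13$
points of weight at most $2$. For $n=6$, take $19$ of the $25$ points of weight at
most $2$, not all coplanar.

A plane polynomial of degree $5$, $4$ or $3$ vanishing on the pentagon can be given
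arbitrary differentials at any $5$, $4$ or $2$ vertices respectively. To do so,
prescribe the tangential parts by interpolation on the circle, and correct the
normal parts by a multiple of $|z|^2-1$. Fix a plane factor. The fibres of $S$ over
points of weight $0,1,2$ in the other factors have at most $5,4,2$ elements, and
the other fibres are empty. Multiplying by the triangular system in the other
factors, we can therefore prescribe the differentials on $S$ in the directions of
this plane, keeping them zero in the other directions. For the line factor use
$(x^2-1)P_3$, noting that all weights are at most $3$ when $n=3$. This proves (a)
of Lemma \ref{jets}.

For (b), let $b_1,\dots,b_k$ be the quadrics $|z|^2-1$ and $x^2-1$ of the
$k=\lceil n/2\rceil$ factors. Then $b_ib_jP_1\subseteq K$. As $k<n$, the Hessian of
$f$ is not a form in $db_1,\dots,db_k$. So the traceless tensors map onto
$\Sym^2\C^k$. As in the case $d=5$ of Lemma \ref{tstar}, it now suffices to split
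$S$ into $\binom{k+1}2$ affinely independent sets. No three points of $G$ are
collinear. For $n=3$ take three triples. For $n=6$ take one non-coplanar quadruple
and five triples. For $n=4$ take
\[
 \{11,21,31,12,13\},\quad\{41,51,22,33\},\quad\{14,15,23,32\}. \qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{main}}
By Theorem \ref{GM} we may assume that $r\ge2$, so that $\theta\le N/(n+2)$. We
show that $D\ne1$ for every perfect quadruple with $d\ge4$. Recall that $q$
divides $nN$, since $q(n+r)=nN$.

\subsection{Ternary forms}
Let $n=2$, and use the system of \S\ref{plane}. If $q$ is even, then $\theta$ is an
integer and $\theta\le\lfloor N/4\rfloor\le\eta$, so Proposition \ref{real}(ii)
applies. If $q\ge3d$, then $s\le\eta$, and (i) applies. If $q$ is odd and
$q\le3d-5$, then $s'=q$, and Proposition \ref{elliptic}(a) applies. (For $d=4$ the
only such values are $q=3,5$.)

There remain the odd values $q=3d-j$ with $1\le j\le4$. Since $q$ divides
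$(3d+3)(3d+6)$, it divides $(j+3)(j+6)$. The only case with $d\ge4$ in which $q$
divides $(d+1)(d+2)$ is $(n,d,r,s)=(2,13,4,70)$. Here the system of \S\ref{ci} has
$\eta=36$, $\varepsilon=0$ and $t^*=18$, and (iii) holds with $t=17$.

\subsection{The size of $\eta$}
From now on $n\ge3$. By Proposition \ref{elliptic}(b) we may assume that
\[
 \theta>2d-3 .
\]
We use the system of \S\ref{ci} unless stated otherwise. Put
$\kappa(n,d)=nN_m/N$. By (\ref{koszul}), $\eta\ge(1-\kappa)N+3$.

Replacing $d$ by $d+2$ decreases $\kappa$, because
\[
 1+\frac n{m+1}<\Big(1+\frac n{d+1}\Big)\Big(1+\frac n{d+2}\Big).
\]
Replacing $n$ by $n+1$ multiplies $\kappa$ by
$\frac{(n+1)(n+m+1)}{n(n+d+1)}$, which is at most $1$ for $d\ge6$. We record
\begin{equation}\label{kappa}
\begin{array}{c|cccccc}
 (n,d)&(3,6)&(5,7)&(6,7)&(3,9)&(4,9)&(3,11)\\ \hline
 \kappa&5/7&35/44&105/143&42/55&504/715&9/13
\end{array}
\end{equation}
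and $\kappa(n,4)=12n/\big((n+3)(n+4)\big)$. So for $d\ne5$ we have $\kappa\le4/5$,
except at $(n,d)=(3,4),(4,4),(5,4),(3,7),(4,7)$. For these pairs $(\eta,N)$ is
$(8,35),(16,70),(31,126),(27,120),(80,330)$. Hence
\begin{equation}\label{eta}
 \eta\ge N/5+2\qquad\text{if } d\ne5 \text{ and } (n,d)\ne(3,4).
\end{equation}
For $d=5$ we have $N-\eta=n(n+1)(n^2+2n+9)/6$. The inequality $\eta\ge N/7$
becomes $(n-7)(3n^3-7n^2+24n)+360\ge0$, so
\begin{equation}\label{eta5}
 \eta\ge N/7\qquad\text{if } d=5 \text{ and } n\ge7 .
\end{equation}
For $d=5$ and $n=4,5,6$, the values of $\eta$ are $16,32,63$.

\subsection{Integral $\theta$}
The estimates above give $\theta\le N/(n+2)<\eta$, except when $(n,d)=(3,4)$, or
when $d=5$ and $n\le5$. In the first case $\theta\le7<8=\eta$ directly. In the
second, $\theta$ divides $N$ and is at most $8,21,36$ for $n=3,4,5$, so the pentagon
system has $\theta<\eta$ by (\ref{pent-eta}). In all cases Proposition
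\ref{real}(ii) applies.

\subsection{Fractional $\theta$}
Now suppose that $\theta$ is not an integer, so that $r$ and $n$ have a common
factor. There is no such quadruple with $(n,d)=(3,4)$ and $\theta>5$. The three
quadruples
\begin{equation}\label{three}
 (3,5,3,28),\qquad(4,5,4,63),\qquad(6,5,3,154)
\end{equation}
satisfy Proposition \ref{real}(iii) for the pentagon system, with $t=9,13,19$, by
(\ref{pent-eta}) and Lemma \ref{pent-t}. We exclude them from now on.

For the others we apply (iii) with $t=\min\{\lfloor\theta\rfloor,t^*\}$, or else
(i). It is enough to prove
\begin{align}
 s-\eta+\varepsilon&\le(r-1)\lfloor\theta\rfloor,\tag{A}\\
 s-\eta+\varepsilon&\le(r-1)\,t^*\qquad\text{whenever }\theta\ge t^*+1 .\tag{B}
\end{align}

\smallskip
\noindent\emph{Proof of} (A).
Since $s-(r-1)\lfloor\theta\rfloor<\theta+r-1$, it suffices that $\theta+r\le\eta$.
The function $\theta+r=\theta+N/\theta-n$ is convex in $\theta$, so
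\[
 \theta+r\le\max\Big\{\frac N{n+2}+2,\ \ \frac N{2d-3}+2d-3-n\Big\}.
\]
The right side is at most $N/5+2$ if $d=4$ and $n\ge4$. The same bound holds for
$d\ge6$, because then $N\ge\binom{d+3}3\ge\frac{45}2(d-4)$. For $d=5$ and $n\ge7$
the right side is at most $N/7$. So (A) follows from (\ref{eta}) and (\ref{eta5}),
except when $d=5$ and $n\le6$.

In that case $\varepsilon=0$. Running through the divisors $q>7n$ of $nN$ leaves
the following pairs $(r,s)$. Each is followed by $s-(r-1)\lfloor\theta\rfloor$,
which is smaller than $\eta$.
\[
\begin{array}{c|c|l}
 n&\eta&\\ \hline
 4&16&(8,84)\colon14\\
 5&32&(30,216)\colon13,\ \ (25,210)\colon18,\ \ (15,189)\colon21,\\
  &  &(10,168)\colon24,\ \ (5,126)\colon26\\
 6&63&(57,418)\colon26,\ \ (38,399)\colon29,\ \ (30,385)\colon37,\\
  &  &(22,363)\colon27,\ \ (12,308)\colon33,\ \ (6,231)\colon41
\end{array}
\]

\smallskip
\noindent\emph{Proof of} (B).
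We use the identity $s-\eta=(N-\eta)-n\theta$.

Let $d=4$. Then $N-\eta=nt^*+n(n+5)/2$, so $s-\eta\le n(n+3)/2\le2t^*-1$. This
settles $r\ge3$. If $r=2$, then $n$ is even and $n\ne4$, so
$\theta=(n+1)(n+3)(n+4)/24\ge t^*+3$. Hence $s-\eta\le n(n-1)/2<t^*$.

Let $d=5$. Then $N-\eta=nt^*+n(n+1)^2/2$, so $s-\eta<n(n+1)^2/2\le4t^*$. This
settles $r\ge5$. If $r\le4$ and $n\ge12$, then
\[
 \theta\ge\frac{(n+1)(n+2)(n+3)(n+5)}{120}\ge\frac{(n+1)(n^2+2n+9)}6=\frac{N-\eta}n,
\]
so $s\le\eta$. For $r\le4$ and $n\le11$, the only perfect quadruples with
fractional $\theta$ besides (\ref{three}) are $(8,5,4,429)$ and $(10,5,4,858)$. For
these $(\eta,t^*)$ is $(219,93)$ and $(638,176)$, and (B) holds.

Let $d\ge6$. Then $N-\eta\le nN_m-\binom n2$ and $N_m\le2t^*+1$. If $r\ge n+1$,
then $s-\eta\le nt^*-3$, as required. Suppose that $r\le n$. Since
$\binom n2\ge1+(r-1)/2$, it suffices to show that
$(r-1)N_m/2+n\theta\ge nN_m$. After division by $N_m$, this reads
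\[
 \frac{n+r}2+\frac{n^2}{\kappa\,(n+r)}\ge\frac{3n+1}2 .
\]
By the inequality of arithmetic and geometric means, it holds if
$\kappa\le8n^2/(3n+1)^2$. This bound increases with $n$. It equals $18/25$ at
$n=3$ and $288/361$ at $n=6$. By (\ref{kappa}) and the monotonicity of $\kappa$,
only $(n,d)=(3,7),(4,7),(5,7),(3,9)$ remain. For these pairs, the perfect
quadruples with $2\le r\le n$ and fractional $\theta$ are as follows.
\[
\begin{array}{c|ccc}
 (n,d,r,s)&(4,7,4,165)&(5,7,5,396)&(3,9,3,110)\\ \hline
 s-\eta&85&174&46\\
 (r-1)t^*&105&252&56
\end{array}
\]
This proves (B), and completes the proof of Theorem \ref{main}. \qed

\section{Open problems}
We expect (\ref{list}) to be complete in degrees two and three as well, but we
have not proved this. The line joining two singular points of a cubic lies on the
cubic. So a cubic has at most one solitary point, and Proposition \ref{real} is of
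little use there. Larger elliptic curves should widen the range of Proposition
\ref{elliptic}, but the case in which $r$ and $s$ are coprime seems to need
another idea.

It would be interesting to allow forms of different degrees. The new canonical
form for two ternary cubics and a quartic, found in \cite{AGMO}, shows that
exceptions then occur in degree four.

Finally, our arguments do not compute $D$. For the quadruple $(2,4,4,10)$, singled
out in \cite{Ch}, Proposition \ref{elliptic}(a) shows only that $D\ge2$.

\end{document}
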